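# A stabilized Eulerian finite element method for the free boundary Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves convergence of a fully discrete finite element method for the three-dimensional incompressible Euler equations with a free surface. The fluid has neither viscosity nor surface tension, the flow may be rotational, and the surface may overturn. The method works on a fixed simplicial mesh. It moves a level set function by the stabilized trace finite element method (TraceFEM), computes the pressure by a cut finite element method, and uses an explicit Runge–Kutta scheme in time. Each step ends with two stabilized projections, which extend the solution to a narrow band. For elements of any degree $k\ge3$, a Runge–Kutta scheme of order $k$ and any fixed ratio $\Delta t/h$, the velocity and the position of the surface converge with order $k$ in $L^\infty(L^2)$, as long as the solution is smooth and satisfies the Taylor sign condition. The proof shows that the stabilization controls the smoothness of the error. Stability is then inherited from the linearized differential equations through consistency.

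## 1. Introduction

In many applications of partial differential equations on evolving surfaces, the surface is itself unknown and is moved by a fluid. Water waves are the classical example. Level set methods on a fixed mesh suit such flows, since the surface may deform strongly or overturn. This paper gives an error analysis for a method of this kind in the case where the equations provide no dissipation at all.

Lehrenfeld, Olshanskii and Xu [18] introduced a simple Eulerian time stepping method for transport and diffusion on a prescribed surface. A volume penalty on normal derivatives extends the TraceFEM solution to a narrow band, so that difference quotients in time make sense. They analyzed the backward Euler scheme and listed transport dominated problems, Runge–Kutta schemes and higher order among the open questions. The approach has since been carried over to moving domains [17], higher order [21], linearized Navier–Stokes equations [22] and topological changes [23]. A narrow band method for the level set equation with a given velocity is studied in [24].

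Error estimates for an unknown boundary are recent. On moving fitted meshes, Li, Ma and Qiu [19] treat two-phase Navier–Stokes flow without surface tension, and Bai, Garcke and Veerapaneni [2] treat two-phase Stokes flow with surface tension. On a fixed mesh, Fernández, Li and Olshanskii [12] analyze a semi-discrete method for fluid–structure interaction. The closest level set result is that of Burman and Li [8], who prove order $k\ge3$ for a semi-discrete method in which an elliptic bulk problem drives the boundary. In all these coupled problems, a viscous or diffusive term controls the bulk error in $H^1$, and with it the trace of the error on the moving boundary.

For inviscid free surface flow, the convergence proofs known to us concern potential flow and boundary integral methods. See Beale, Hou and Lowengrub [4] in two dimensions and Hou and Zhang [14] in three. These proofs use uniform parameter grids, Fourier filters and a careful matching of discrete singular operators. Finite element schemes for water waves can be unstable on unstructured meshes, and in practice they are stabilized by diffusion or filtering [25, 11]. We are not aware of a convergence proof for a finite element or level set method for the nonlinear problem, or for any numerical method when the flow has general vorticity.

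The present paper gives such a proof. The main result, Theorem 5.8, states that
$$
\max_n\Big(\|\mathbf w_h^n-\mathbf w(t_n)\|_{L^2(\Omega(t_n))}+\|\operatorname{dist}(\cdot,\Gamma(t_n))\|_{L^2(\Gamma_h^n)}\Big)\le Ch^k
$$
for the computed velocity $\mathbf w_h^n$ and the computed surface $\Gamma_h^n$. Here $k\ge3$ is arbitrary and $\Delta t$ is proportional to $h$. Only linear symmetric positive definite systems are solved.

The energy argument of [17, 18] meets three obstacles in this problem. First, the linearized equations control only $L^2$ norms. The terms that couple velocity and surface are unbounded in these norms, and they cancel only in the exact equations. Second, without diffusion the $L^2$ norms on two consecutive fluid domains cannot be compared up to a factor $1+C\Delta t$. Third, an explicit Runge–Kutta scheme need not be stable for a skew-symmetric operator.

One observation removes all three obstacles. A penalty on the jumps of all derivatives splits the error into a smooth function, with a bound on its derivatives of order $k+1$, and a small remainder. On the smooth part, one time step agrees with the linearized differential equations up to a consistency error. With a suitable weight, the same penalty absorbs this consistency error.

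The principle that dissipation matched to the order of accuracy yields stability goes back to Kreiss [16] for difference schemes. Our treatment of the nonlinear terms follows an idea of Strang [28]. Jump penalties were combined with explicit Runge–Kutta schemes on fixed domains in [6]. The energy of the linearized problem is known from the theory of the differential equations [3, 15]. The method uses extension velocities [1], the ghost penalty [5], the unfitted Nitsche method [7] and the implicit extensions of [17, 18].

Section 2 states the problem. Section 3 studies the time discretization and proves the basic stability estimate for smooth perturbations. Section 4 defines the fully discrete method, which is analyzed in section 5. Section 6 bounds the condition numbers, and section 7 discusses limitations and open problems.

## 2. Mathematical problem

Let $Q=\mathbb T^2\times(0,H)$ be a horizontally periodic box. The fluid occupies an open set $\Omega(t)\subset Q$ with boundary $\Gamma(t)\cup\Sigma$. The free surface $\Gamma(t)\subset Q$ is smooth and closed, and need not be connected or a graph. The set $\Sigma$ is either the bottom $\mathbb T^2\times\{0\}$ (water waves) or empty (a liquid drop). With gravity $\mathbf g=(0,0,-g)$, the equations are
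$$
\begin{aligned}
\partial_t\mathbf w+\mathbf w\cdot\nabla\mathbf w+\nabla p=\mathbf g,\quad \operatorname{div}\mathbf w&=0&&\text{in }\Omega(t),\\
p=0,\quad V&=\mathbf w\cdot\mathbf n&&\text{on }\Gamma(t),\\
w_3&=0&&\text{on }\Sigma .
\end{aligned}\tag{2.1}
$$
Here $\mathbf n$ is the outward normal and $V$ is the normal velocity of $\Gamma(t)$. We assume that (2.1) has a $C^\infty$ solution on $[0,T]$ which satisfies the Taylor sign condition
$$
-\mathbf n\cdot\nabla p\ge2a_0>0\quad\text{on }\Gamma(t).\tag{2.2}
$$
Local well-posedness under (2.2) is known in several geometric settings [29, 20, 9, 15]. Without this condition the problem can be ill-posed [10].

We extend $\mathbf w$ and $p$ smoothly to $\overline Q\times[0,T]$, with $\mathbf w=0$ near $\partial Q\setminus\Sigma$. Let $\phi$ be a smooth function which is negative in the fluid, positive outside, and equal to the signed distance near $\Gamma(t)$. Near $\Gamma(t)$ we write $\mathbf n=\nabla\phi$, denote the closest point projection by $\mathbf P_t$, and set
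$$
a:=-p/\phi\ge a_0 .
$$
The function $a$ is smooth, and $\partial_t\phi=-(\mathbf w\cdot\nabla\phi)\circ\mathbf P_t$ near $\Gamma(t)$.

We now write (2.1) as an evolution equation for $Y=(\mathbf w,\phi)$. Let $Z=(\mathbf v,\chi)$ be a smooth pair with $v_3=0$ on $\Sigma$ and with $\chi$ close in $C^2$ to some $\phi(t)$. Define $p[Z]$ and $B[Z]$ by
$$
-\Delta p[Z]=\operatorname{tr}(\nabla\mathbf v\nabla\mathbf v)\ \text{ in }\{\chi<0\},\qquad p[Z]=0\ \text{ on }\{\chi=0\},\qquad \partial_3p[Z]=-g\ \text{ on }\Sigma,\tag{2.3}
$$
$$
B[Z]=-\mathbf v\cdot\nabla\chi\ \text{ on }\{\chi=0\},\qquad \nabla\chi\cdot\nabla B[Z]=0\ \text{ near }\{\chi=0\}.\tag{2.4}
$$
We extend $p[Z]$ along the gradient lines of $\chi$ by Seeley's operator [26], and we multiply $B[Z]$ by a fixed cutoff function of $\chi$. Both functions are then smooth on $\overline Q$. The exact solution satisfies
$$
\partial_tY=F(t,Y),\qquad F(t,Z):=\big(\mathbf g-\mathbf v\cdot\nabla\mathbf v-\nabla p[Z],\ B[Z]\big)+R(t),\tag{2.5}
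$$
where the smooth pair $R(t)$ is defined by this identity. It only accounts for the choice of the extensions. Its first component vanishes in $\Omega(t)$, and its second component vanishes near $\Gamma(t)$. The numerical method does not use $R$.

Solutions of (2.3) and (2.4) depend smoothly on parameters, as one sees by a transformation to a fixed domain. Hence $F$ maps smooth families of pairs with finitely many parameters to smooth families.

## 3. Discretization in time

### 3.1. Preliminaries and notation

Let $\Delta t=T/N$, $t_n=n\Delta t$ and $I_n=[t_n,t_{n+1}]$. Fix an integer $k\ge3$. Let $h$ be a small length, later the mesh size, such that
$$
\gamma_1h\le\Delta t\le\gamma_2h\tag{3.1}
$$
with arbitrary fixed $0<\gamma_1\le\gamma_2$. Fix also $c_\delta\ge3+\gamma_2\max|V|$.

We write $(\cdot,\cdot)_G$ and $\|\cdot\|_G$ for the inner product and norm of $L^2(G)$, and $\|\cdot\|_{\infty,G}$ for the maximum norm. The notation $x\lesssim y$ means $x\le Cy$, with $C$ independent of $h$, $\Delta t$, $n$ and the position of the surface in the mesh. The constant may depend on the exact solution, on $T$ and on the fixed parameters of the method. Throughout, $h$ is sufficiently small.

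For the step $I_n$ we use the neighborhoods
$$
\widehat\Omega=\{\phi(t_n)<(c_\delta+2)h\},\qquad U=\{|\phi(t_n)|<(c_\delta+2)h\}.
$$
For $t\in I_n$ they contain the $2h$-neighborhoods of $\Omega(t)$ and $\Gamma(t)$, respectively. Suppose that $f$ is bounded with all its derivatives and vanishes on an open set from which every point of $\widehat\Omega$ has distance $O(h)$. Then Taylor's formula gives
$$
\|f\|_{\infty,\widehat\Omega}\lesssim h^k.\tag{3.2}
$$
This applies to $\operatorname{div}\mathbf w$ and to the first component of $R$.

### 3.2. Time discretization method

Consider an explicit Runge–Kutta scheme with $S$ stages and order at least $k$. We write its final update as stage $S+1$. A step of length $\tau$ from $(t,Z_0)$ then reads
$$
Z_i=Z_0+\tau\sum_{j<i}\alpha_{ij}F(t+c_j\tau,Z_j),\qquad i=1,\dots,S+1,\tag{3.3}
$$
where $c_i=\sum_j\alpha_{ij}$ and $c_{S+1}=1$. We assume $0\le c_i\le1$. The order conditions state that
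$$
\partial_\tau^m\big(\partial_\tau Z_{S+1}-F(t+\tau,Z_{S+1})\big)\big|_{\tau=0}=0,\qquad m=0,\dots,k-1.\tag{3.4}
$$
Their derivation [13, section II.2] uses only the chain rule at $\tau=0$. It therefore applies to every $F$ that maps smooth families to smooth families, even if $F$ loses spatial derivatives. Indeed, write a smooth curve as its Taylor polynomial plus $\tau^{k+1}$ times a smooth curve, and regard the powers of $\tau$ as independent parameters. This reduces the chain rule to finitely many variables.

The stages started from the exact solution serve as reference values in the analysis.

**Lemma 3.1.** *Let $Y_i^*=(\mathbf w_i^*,\phi_i^*)$ be the stages (3.3) for $t=t_n$, $Z_0=Y(t_n)$ and $\tau=\Delta t$. Put $p_i^*=p[Y_i^*]$, $B_i^*=B[Y_i^*]$ and $a_i^*=-p_i^*/\phi_i^*$. These functions are uniformly bounded with all their derivatives, and the third component of $\mathbf w_i^*$ vanishes on $\Sigma$. Moreover,*
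$$
\begin{gathered}
\|Y_i^*-Y(t_n+c_i\Delta t)\|_{C^1(\overline Q)}\lesssim h^2,\qquad \|Y_{S+1}^*-Y(t_{n+1})\|_{C^1(\overline Q)}\lesssim h^{k+1},\\
\|a_i^*-a(t_n+c_i\Delta t)\|_{\infty,U}\lesssim h .
\end{gathered}\tag{3.5}
$$

*Proof.* For small $\tau$, all these functions are smooth in $(\mathbf x,t,\tau)$ on a compact set. The boundary condition in (2.3) makes the first component of $F(t,Z)$ tangential to $\Sigma$ whenever $\mathbf v$ is.

At $\tau=0$, the curves $Z_i$ and $Y(t+c_i\tau)$ have the same value and first derivative. By (3.4) and (2.5), the curves $Z_{S+1}$ and $Y(t+\tau)$ have the same derivatives up to order $k$. Finally, $a_i^*=a$ on $\Gamma(t)$ for $\tau=0$. Taylor's formula gives (3.5). ∎

### 3.3. Stability of the linearized semi-discrete method

For $f$ on $\Gamma(t)$, let $\mathcal H_tf$ be the harmonic function in $\Omega(t)$ with value $f$ on $\Gamma(t)$ and zero normal derivative on $\Sigma$. We extend it to $Q$ as follows. We pull it back to $\Omega(0)$ by the flow $X_t$ of $\mathbf w$, apply Stein's extension operator [27, Chapter VI], and push the result forward.

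The principal part of the linearization of (2.5) acts on pairs $y=(\mathbf e,\psi)$, with $\mathbf e$ defined on $\widehat\Omega$ and $\psi$ on $U$:
$$
L(t)y=\Big(-\mathbf w\cdot\nabla\mathbf e+\nabla\mathcal H_t(a\psi),\ \ -(\mathbf e\cdot\mathbf n+\mathbf w\cdot\nabla\psi)\circ\mathbf P_t\Big),\qquad t\in I_n.\tag{3.6}
$$
We use the energy and the norms
$$
\mathcal E_t(y)=\|\mathbf e\|_{\Omega(t)}^2+(a\psi,\psi)_{\Gamma(t)},\qquad \|y\|_l=\|\mathbf e\|_{H^l(\widehat\Omega)}+h^{-1/2}\|\psi\|_{H^l(U)}.
$$
Let $\Gamma'$ be $\Gamma(t)$ with $t\in I_n$, or a level surface of $\phi(t_n)$ in $U$. Integration along normals gives
$$
\|f\|_{\Gamma'}\lesssim h^{-1/2}\big(\|f\|_U+h\|\nabla f\|_U\big).\tag{3.7}
$$

**Lemma 3.2.** *For $i,l\ge0$, $t\in I_n$ and smooth $y=(\mathbf e,\psi)$,*
$$
\|\partial_t^i\mathcal H_t(a\psi)\|_{H^l(Q)}\lesssim\sum_{m\le l+i}\|\nabla^m\psi\|_{\Gamma(t)},\tag{3.8}
$$
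$$
\|\partial_t^iL(t)y\|_l\lesssim\|y\|_{l+i+1}+h\|y\|_{l+i+2}.\tag{3.9}
$$

*Proof.* After the pullback, $\mathcal H_t$ becomes the solution operator of an elliptic problem on $\Omega(0)$ whose coefficients are smooth in $(\mathbf x,t)$. The Dirichlet and Neumann boundaries are disjoint. This operator and its time derivatives are therefore bounded from $H^l(\Gamma(0))$ to $H^l(\Omega(0))$. For $l\ge1$ this is elliptic regularity, and for $l=0$ it follows by duality. Stein's operator is bounded in every $H^l$. Each time derivative of a composition with $X_t$ or $X_t^{-1}$ costs one spatial derivative. This proves (3.8).

Since $U$ has width $O(h)$, the chain rule gives
$$
h^{-1/2}\|\partial_t^i(f\circ\mathbf P_t)\|_{H^l(U)}\lesssim\sum_{m\le l+i}\|\nabla^mf\|_{\Gamma(t)}
$$
for time-independent $f$. Smooth time-dependent factors do not change this bound. We estimate the traces of $\psi$ by (3.7), and those of $\mathbf e$ by $\|\nabla^m\mathbf e\|_{\Gamma(t)}\lesssim\|\mathbf e\|_{H^{m+1}(\Omega(t))}$. This yields (3.9). ∎

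Let two numbers $0<E\le D$ with $hD\lesssim E$ be given. Later, $E$ will be the size of the error and $D$ its size in the norm of the stabilization. Put
$$
\mu_l=E\quad\text{for }l\le k,\qquad \mu_l=hD\quad\text{for }l\ge k+1 .
$$
We write $y\in\mathcal S_m$ if $y=(\mathbf e,\psi)$ is smooth, $e_3=0$ on $\Sigma$, and
$$
h^l\|y\|_l\lesssim\mu_{l+m}\qquad\text{for all }l\ge0.\tag{3.10}
$$
The constants may depend on $l$, but not on $E$ or $D$. Note that $\mathcal S_{m+1}\subset\mathcal S_m$. The operator $L(t)$ preserves the condition $e_3=0$ on $\Sigma$. Hence (3.9) and (3.1) give
$$
y\in\mathcal S_m\quad\Longrightarrow\quad\Delta t^{\,i+1}\partial_t^iL(t)y\in\mathcal S_{m+i+1}.\tag{3.11}
$$

The next lemma is the basic stability estimate.

**Lemma 3.3.** *Let $z_0=(\mathbf e_0,\psi_0)\in\mathcal S_0$ satisfy $\|\operatorname{div}\mathbf e_0\|_{\Omega(t_n)}\lesssim D$. Define*
$$
z_i=z_0+\Delta t\sum_{j<i}\alpha_{ij}L(t_n+c_j\Delta t)z_j,\qquad i=1,\dots,S+1.\tag{3.12}
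$$
*Then $z_i\in\mathcal S_0$ for all $i$, and*
$$
\mathcal E_{t_{n+1}}(z_{S+1})\le\mathcal E_{t_n}(z_0)+C\Delta t\,ED .
$$

*Proof.* Let $z_i(\theta)$, $0\le\theta\le1$, be defined by (3.12) with $\Delta t$ replaced by $\theta\Delta t$. The product rule, (3.11) and induction over $i$ show that $\partial_\theta^mz_i(\theta)\in\mathcal S_m$ for all $m$, uniformly in $\theta$.

Put $t=t_n+\theta\Delta t$ and $z=z_{S+1}(\theta)=(\mathbf e,\psi)$. Consider the defect
$$
d=(\mathbf d_1,d_2)=\partial_\theta z-\Delta t\,L(t)z .
$$
We have $\partial_\theta^kd\in\mathcal S_{k+1}$. By (3.4), applied to the linear map $L$, the derivatives of $d$ of order less than $k$ vanish at $\theta=0$. Taylor's formula therefore gives $d\in\mathcal S_{k+1}$. With (3.7) we obtain
$$
\|\mathbf d_1\|_{\Omega(t)}+h\|\nabla\mathbf d_1\|_{\Omega(t)}+\|d_2\|_{\Gamma(t)}\lesssim hD,\qquad \|\mathbf e\|_{\Omega(t)}+h\|\nabla\mathbf e\|_{\Omega(t)}+\|\psi\|_{\Gamma(t)}\lesssim E.\tag{3.13}
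$$

Write $\partial^\bullet=\partial_\theta+\Delta t\,\mathbf w\cdot\nabla$ and $\pi=\mathcal H_t(a\psi)$. By the definition of $d$,
$$
\partial^\bullet\mathbf e=\Delta t\,\nabla\pi+\mathbf d_1\ \text{ in }\Omega(t),\qquad \partial^\bullet\psi=-\Delta t\,\mathbf e\cdot\mathbf n+d_2\ \text{ on }\Gamma(t).
$$
Since $\pi$ is harmonic in $\Omega(t)$, the first equation implies
$$
\partial^\bullet\operatorname{div}\mathbf e=-\Delta t\operatorname{tr}(\nabla\mathbf w\nabla\mathbf e)+\operatorname{div}\mathbf d_1 .
$$
By (3.13), the right-hand side has $L^2$ norm $\lesssim D$. The flow of $\mathbf w$ preserves volume in the fluid, so $\|\operatorname{div}\mathbf e\|_{\Omega(t)}\lesssim D$ for all $\theta$.

The transport theorems on $\Omega(t)$ and $\Gamma(t)$, together with (3.13), now give
$$
\frac{d}{d\theta}\mathcal E_t(z)\le2\Delta t\Big((\nabla\pi,\mathbf e)_{\Omega(t)}-(a\psi,\mathbf e\cdot\mathbf n)_{\Gamma(t)}\Big)+C\Delta t\,E^2+ChED .
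$$
The expression in parentheses equals $-(\pi,\operatorname{div}\mathbf e)_{\Omega(t)}$, because $\pi=a\psi$ on $\Gamma(t)$ and $e_3=0$ on $\Sigma$. By (3.8) we have $\|\pi\|_{\Omega(t)}\lesssim E$. Integration over $\theta$ completes the proof. ∎

## 4. Discretization in space and time

### 4.1. Fully discrete method

Let $\mathcal T_h$ be a shape regular, quasi-uniform, periodic tetrahedral mesh of $Q$ with maximal diameter $h$. For a union $G$ of elements, $V_h(G)$ denotes the space of continuous piecewise polynomials of degree $k$ on $G$. We set $\mathbf V_h(G)=\{\mathbf v\in V_h(G)^3:v_3=0\text{ on }\Sigma\}$ and write $I_h$ for nodal interpolation. The jump penalty is
$$
j_G(u,v)=\sum_{\sigma}\sum_{l=1}^kh^{2l+1}\big([\partial_\sigma^lu],[\partial_\sigma^lv]\big)_\sigma .
$$
The sum runs over the interior faces $\sigma$ of $G$, and $\partial_\sigma$ is the derivative normal to $\sigma$.

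At time $t_n$ we have a surface $\Gamma_h^n$ and a fluid domain $\Omega_h^n$. The narrow band $\mathcal O^n$ is the union of the elements at distance less than $c_\delta h$ from $\Gamma_h^n$. The active domain is $\mathcal D^n=\Omega_h^n\cup\mathcal O^n$. The discrete solution is
$$
Y_h^n=(\mathbf w_h^n,\phi_h^n)\in\mathbf V_h(\mathcal D^n)\times V_h(\mathcal O^n).
$$
Initially $Y_h^0=I_hY(0)$, $\Gamma_h^0=\{I_h\phi(0)=0\}$ and $\Omega_h^0=\{I_h\phi(0)<0\}$.

A function $\phi_h\in V_h(\mathcal O^n)$ defines a geometry
$$
\Gamma_h=\{\phi_h=0\},\qquad\Omega_h=\{\phi_h<0\}\cup(\mathcal D^n\setminus\mathcal O^n),\qquad\mathbf n_h=\nabla\phi_h/|\nabla\phi_h| .
$$
Let $\omega_h$ be the union of the elements at distance less than $h$ from $\Gamma_h$. If $\Gamma_h$ contains part of a face, gradients there are taken from one fixed side. For this geometry and active sets $\mathcal D,\mathcal O$ we define
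$$
\begin{aligned}
s_\Gamma(u,v)&=h^{-1}(\mathbf n_h\cdot\nabla u,\mathbf n_h\cdot\nabla v)_{\omega_h}+h^{-3}j_{\mathcal O}(u,v),\\
s_\Omega(\mathbf u,\mathbf v)&=(\operatorname{div}\mathbf u,\operatorname{div}\mathbf v)_{\mathcal D}+h^{-2}j_{\mathcal D}(\mathbf u,\mathbf v),\\
A(u,q)&=(\nabla u,\nabla q)_{\Omega_h}-(\mathbf n_h\cdot\nabla u,q)_{\Gamma_h}+(u,\lambda h^{-1}q-\mathbf n_h\cdot\nabla q)_{\Gamma_h}+h^{-2}j_{\mathcal O}(u,q).
\end{aligned}
$$
The first term of $s_\Gamma$ is the normal derivative stabilization of [18], with the same scaling. The form $A$ is the Nitsche form with a sufficiently large fixed parameter $\lambda$.

*The discrete vector field.* Let $Y_h=(\mathbf w_h,\phi_h)\in\mathbf V_h(\mathcal D^n)\times V_h(\mathcal O^n)$. Use the geometry of $\phi_h$ and the active sets $\mathcal D^n,\mathcal O^n$. Find $p_h\in V_h(\mathcal D^n)$, $\mathbf W_h\in\mathbf V_h(\mathcal D^n)$ and $B_h\in V_h(\mathcal O^n)$ such that
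$$
A(p_h,q)=(\operatorname{tr}(\nabla\mathbf w_h\nabla\mathbf w_h),q)_{\Omega_h}+(g,q)_\Sigma,\tag{4.1a}
$$
$$
(\mathbf W_h,\mathbf v)_{\mathcal D^n}=(\mathbf g-\mathbf w_h\cdot\nabla\mathbf w_h-\nabla p_h,\mathbf v)_{\mathcal D^n},\tag{4.1b}
$$
$$
(B_h,\chi)_{\Gamma_h}+h^2s_\Gamma(B_h,\chi)=-(\mathbf w_h\cdot\nabla\phi_h,\chi)_{\Gamma_h}\tag{4.1c}
$$
for all test functions in the same spaces. Set $F_h(Y_h)=(\mathbf W_h,B_h)$.

One time step consists of two parts.

*Prediction.* Compute the Runge–Kutta stages
$$
Y_{h,i}=Y_h^n+\Delta t\sum_{j<i}\alpha_{ij}F_h(Y_{h,j}),\qquad i=1,\dots,S+1,\tag{4.2}
$$
and put $(\widetilde{\mathbf w}_h,\widetilde\phi_h)=Y_{h,S+1}$. The geometry of $\widetilde\phi_h$ defines $\Gamma_h^{n+1}$ and $\Omega_h^{n+1}$, and thus $\mathcal O^{n+1}$ and $\mathcal D^{n+1}$. The pressure of the first stage is denoted by $p_h^n$.

*Correction.* Use the geometry of $\widetilde\phi_h$ and the new active sets. Find $Y_h^{n+1}\in\mathbf V_h(\mathcal D^{n+1})\times V_h(\mathcal O^{n+1})$ such that, for all $(\mathbf v,\chi)$ in this space,
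$$
(\mathbf w_h^{n+1},\mathbf v)_{\Omega_h^{n+1}}+\Delta t\,s_\Omega(\mathbf w_h^{n+1},\mathbf v)=(\widetilde{\mathbf w}_h,\mathbf v)_{\Omega_h^{n+1}},\tag{4.3a}
$$
$$
(\phi_h^{n+1},\chi)_{\Gamma_h^{n+1}}+\Delta t\,s_\Gamma(\phi_h^{n+1},\chi)=\Delta t\,h^{-1}(1,\mathbf n_h\cdot\nabla\chi)_{\omega_h}.\tag{4.3b}
$$
The correction extends the solution to the new active sets. Equation (4.3b) also keeps the level set function close to a distance function. Note that the method does not use the Taylor coefficient $a$.

**Remark 4.1** (Numerical integration). As in [18], integrals over the discrete surfaces are assumed to be evaluated exactly. We assume the same for the discrete domains. No assumption is made on the accuracy or regularity of the computed geometry. These properties are part of the result.

**Remark 4.2** (Weight of the penalty). The following heuristic explains the scaling and is not used in the proofs. For transport with constant coefficients, a step of order $k$ amplifies a mode with wave number $\xi$ by at most $1+C|h\xi|^{k+1}$. The correction divides the mode by about $1+ch^{-1}|h\xi|^{2k+2}$. The quotient is at most $1+O(h)$, whatever the value of $C$. For this reason $\gamma_2$ in (3.1) need not be small.

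## 5. Analysis of the fully discrete method

We first show that the stabilization controls volume norms (section 5.1) and smoothness (section 5.2). Section 5.3 compares the discrete stages with the linearized stages of Lemma 3.3. Stability and the error estimate follow in sections 5.4 and 5.5.

### 5.1. Volume control by the stabilization

For a continuous, piecewise $C^1$ function on a union $G$ of elements $K$, and for a pair $y=(\mathbf e,\psi)$, put
$$
N_G(v)^2=h^3\sum_{K\subset G}\big(\|v\|_{\infty,K}^2+h^2\|\nabla v\|_{\infty,K}^2\big),\qquad |\!|\!|y|\!|\!|=N_{\mathcal D}(\mathbf e)+h^{-1/2}N_{\mathcal O}(\psi).
$$
The norm $N_G(v)$ dominates $\|v\|_G+h\|\nabla v\|_G$, and on $V_h(G)$ it is equivalent to $\|v\|_G$. For smooth $v$, scaled Sobolev and interpolation inequalities give
$$
N_G(v)\lesssim\sum_{l\le3}h^l\|v\|_{H^l(G)},\qquad N_G(v-I_hv)+j_G(I_hv,I_hv)^{1/2}\lesssim h^{k+1}\|v\|_{H^{k+1}(G)}.\tag{5.1}
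$$

We say that a finite element function $\phi_h$ *resolves* $\Gamma(t)$ if $|\phi_h-\phi(t)|\lesssim h^2$ on its band. From now on we assume that $\Gamma_h^n$ is the zero level of a function that resolves $\Gamma(t_n)$. This holds for $n=0$ and will be verified by induction. By the choice of $c_\delta$,
$$
\{|\phi(t)|<2h\}\subset\mathcal O^n\subset U,\qquad\{\phi(t)<2h\}\subset\mathcal D^n\subset\widehat\Omega\qquad\text{for }t\in I_n .
$$

Let $\phi_h\in V_h(\mathcal O^n)$ resolve $\Gamma(t)$ for some $t\in I_n$. In the rest of this subsection $(\mathcal D,\mathcal O)=(\mathcal D^n,\mathcal O^n)$. If $\phi_h=\widetilde\phi_h$ and $t=t_{n+1}$, the same statements and proofs also hold for $(\mathcal D^{n+1},\mathcal O^{n+1})$.

An inverse inequality for $\phi_h-I_h\phi(t)$ gives
$$
|\nabla\phi_h-\mathbf n|+|\mathbf n_h-\mathbf n|\lesssim h.\tag{5.2}
$$
Hence $\Gamma_h$ is a Lipschitz normal graph over $\Gamma(t)$, of height $O(h^2)$ and slope $O(h)$. The ratio of the surface measures is $1+O(h^2)$. Each element contains an area $O(h^2)$ of either surface and a volume $O(h^4)$ of the region between them. Summation over the elements yields
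$$
\|v\|_{\Gamma(t)}+\|v\|_{\Gamma_h}+h\|\nabla v\|_{\Gamma_h}\lesssim h^{-1/2}N_{\mathcal O}(v),\tag{5.3}
$$
$$
\|v-v\circ\mathbf P_t\|_{\Gamma_h}\lesssim h^{1/2}N_{\mathcal O}(v),\tag{5.4}
$$
$$
\big|\,\|\mathbf e\|_{\Omega_h}^2+(a\psi,\psi)_{\Gamma_h}-\mathcal E_t(y)\big|\lesssim h\,|\!|\!|y|\!|\!|^2.\tag{5.5}
$$

Next we recall how the jump penalty acts; cf. [5, 17]. Let $G$ be $\mathcal D$ or $\mathcal O$. It consists of all elements that meet an open neighborhood of the discrete domain or surface. Two points of this neighborhood at distance $O(h)$ are joined inside it by a path of length $O(h)$, which may be chosen to avoid the edges of the mesh. Thus any two elements $K,K'\subset G$ at distance $O(h)$ are joined in $G$ by a chain of face neighbors of bounded length.

For $v\in V_h(G)$, let $v_K$ be the polynomial that equals $v$ on $K$. The difference of the two polynomials at a face is a Taylor polynomial in the normal direction, and its coefficients are the jumps in $j_G$. Summing along the chain, we obtain, at distance $O(h)$ from $K$,
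$$
h^l|\nabla^l(v_K-v_{K'})|\lesssim h^{-3/2}J_K(v),\qquad l\ge0.\tag{5.6}
$$
Here $J_K(v)^2$ is the part of $j_G(v,v)$ that comes from faces at distance $O(h)$ from $K$. In particular, $\sum_KJ_K(v)^2\lesssim j_G(v,v)$.

**Lemma 5.1.** *For $v,q\in V_h(\mathcal D)$, $\chi\in V_h(\mathcal O)$ and sufficiently large $\lambda$,*
$$
\|v\|_{\mathcal D}^2\lesssim\|v\|_{\Omega_h\cap\Omega(t)}^2+j_{\mathcal O}(v,v),\tag{5.7a}
$$
$$
h^{-1}\|\chi\|_{\mathcal O}^2\lesssim\|\chi\|_{\Gamma'}^2+h^2s_\Gamma(\chi,\chi),\qquad\Gamma'\in\{\Gamma_h,\Gamma(t)\},\tag{5.7b}
$$
$$
\|q\|_A^2:=\|q\|_{H^1(\mathcal D)}^2+h^{-1}\|q\|_{\Gamma_h}^2\lesssim A(q,q).\tag{5.7c}
$$

*Proof.* The layer $\Lambda=\{-h/2<\phi(t)<-h/4\}$ lies in $\Omega_h\cap\Omega(t)\cap\omega_h$. Every element of $\mathcal O$ is at distance $O(h)$ from a ball of radius $h/8$ in $\Lambda$. Equivalence of norms for polynomials and (5.6) give
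$$
\|\nabla^lv\|_{\mathcal O}^2\lesssim\|\nabla^lv\|_\Lambda^2+h^{-2l}j_{\mathcal O}(v,v),\qquad l=0,1.\tag{5.8}
$$
This proves (5.7a).

For (5.7b) we integrate along normals, as in [18], and use (5.2) and an inverse inequality:
$$
h^{-1}\|\chi\|_\Lambda^2\lesssim\|\chi\|_{\Gamma'}^2+h\|\mathbf n\cdot\nabla\chi\|_{\omega_h}^2\lesssim\|\chi\|_{\Gamma'}^2+h\|\mathbf n_h\cdot\nabla\chi\|_{\omega_h}^2+h\|\chi\|_{\mathcal O}^2 .
$$
We combine this with (5.8) and absorb the last term.

Finally, $h\|\nabla q\|_{\Gamma_h}^2\lesssim\|\nabla q\|_{\mathcal O}^2$. By (5.8) and Young's inequality, $A(q,q)$ controls $\|\nabla q\|_{\mathcal D}^2+h^{-1}\|q\|_{\Gamma_h}^2$ for large $\lambda$. Integration along normals gives $\|q\|_{\Gamma(t)}\lesssim\|q\|_{\Gamma_h}+\|\nabla q\|_{\mathcal O}$. The Friedrichs inequality on $\Omega(t)$ and (5.7a) then bound $\|q\|_{\mathcal D}$. ∎

Consequently, (4.1) and (4.3) are uniquely solvable whenever the level set function involved resolves the exact surface.

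### 5.2. Smoothness control by the stabilization

Define the discrete error $y^n=(\mathbf e^n,\psi^n)=Y_h^n-I_hY(t_n)$ and the numbers
$$
E_n=h^k+\|\mathbf e^n\|_{\mathcal D^n}+h^{-1/2}\|\psi^n\|_{\mathcal O^n},\qquad D_n^2=E_n^2+s_\Omega(\mathbf e^n,\mathbf e^n)+s_\Gamma(\psi^n,\psi^n).
$$
The forms are those of the correction that produced $Y_h^n$. For $n=0$ we have $y^0=0$ and $E_0=D_0=h^k$. Inverse inequalities give $hD_n\lesssim E_n$. We now use the classes $\mathcal S_m$ of section 3.3 with $E=E_n$ and $D=D_n$.

**Lemma 5.2.** *There is $z_0=(\mathbf e_0,\psi_0)\in\mathcal S_0$ such that*
$$
|\!|\!|y^n-z_0|\!|\!|\lesssim hD,\qquad\|\operatorname{div}\mathbf e_0\|_{\Omega(t_n)}\lesssim D .
$$

*Proof.* Let $(G,\widehat G,v)$ be $(\mathcal D^n,\widehat\Omega,\mathbf e^n)$ or $(\mathcal O^n,U,\psi^n)$. Take a smooth partition of unity $\{\zeta_m\}$ on $\widehat G$, subordinate to balls of radius $h$ with bounded overlap, and with $|\nabla^l\zeta_m|\lesssim h^{-l}$. For each ball choose an element $K_m\subset G$ at distance $O(h)$. If the ball meets $\Sigma$, choose an element with a face in $\Sigma$. Put
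$$
v_0=\sum_m\zeta_mv_{K_m}.
$$
Since $\Sigma$ is flat, this construction preserves the condition $v_3=0$ on $\Sigma$. Inverse inequalities give $h^l\|\nabla^lv_0\|_{\widehat G}\lesssim\|v\|_G$ for all $l$.

For any element $K\subset G$ we have $v_0-v_K=\sum_m\zeta_m(v_{K_m}-v_K)$. By (5.6), at points of $\widehat G$ at distance $O(h)$ from $K$,
$$
h^l|\nabla^l(v_0-v_K)|\lesssim h^{-3/2}J_K(v),\qquad l\ge0 .
$$
For $l\ge k+1$ we have $\nabla^lv_K=0$. Summation over $K$ gives
$$
N_G(v-v_0)+h^l\|\nabla^lv_0\|_{\widehat G}\lesssim j_G(v,v)^{1/2},\qquad l\ge k+1 .
$$
The derivatives of order below $l$ contribute at most $Ch\|v\|_G$ to $h^l\|v_0\|_{H^l(\widehat G)}$. By the definition of $D$,
$$
j_{\mathcal D^n}(\mathbf e^n,\mathbf e^n)^{1/2}+h^{-1/2}j_{\mathcal O^n}(\psi^n,\psi^n)^{1/2}+hE\lesssim hD .
$$
This proves $z_0\in\mathcal S_0$ and the first estimate. The second follows from $\|\operatorname{div}\mathbf e^n\|_{\mathcal D^n}\le D$ and $\|\nabla(\mathbf e^n-\mathbf e_0)\|_{\mathcal D^n}\lesssim D$. ∎

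Let $z_i\in\mathcal S_0$ be the linearized stages (3.12) for this $z_0$. By (5.1) and (3.11), for $t\in I_n$,
$$
|\!|\!|z_i|\!|\!|+h|\!|\!|\nabla z_i|\!|\!|+h|\!|\!|L(t)z_i|\!|\!|\lesssim E,\qquad h^{k+1}\|L(t)z_i\|_{k+1}\lesssim D.\tag{5.9}
$$

### 5.3. Consistency estimate

We make the induction hypothesis
$$
E_n+h^{1/2}D_n\le Mh^k.\tag{5.10}
$$
The constant $M\ge1$ is fixed in section 5.5. The threshold for $h$ may depend on $M$, but *the constants in $\lesssim$ do not*.

Our aim is to prove, for $i=1,\dots,S+1$, that the stage $Y_{h,i}$ is well defined and satisfies
$$
Y_{h,i}-Y_i^*=z_i+r_i,\qquad|\!|\!|r_i|\!|\!|\lesssim hD.\tag{5.11}
$$
In the next three lemmas we assume (5.10), and (5.11) for one index $i$. We drop this index and write $\mathcal D=\mathcal D^n$, $\mathcal O=\mathcal O^n$, and
$$
Y_{h,i}=(\mathbf w_h,\phi_h),\qquad z_i=(\mathbf e_s,\psi_s),\qquad r_i=(\mathbf e_r,\psi_r),\qquad(\mathbf e,\psi)=z_i+r_i .
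$$
The exact solution is evaluated at $t=t_n+c_i\Delta t$. By (5.9), $|\!|\!|(\mathbf e,\psi)|\!|\!|\lesssim E$.

**Lemma 5.3.** *We have $\|\mathbf e\|_{\infty,\mathcal D}\le h$ and $\|\psi\|_{\infty,\mathcal O}\le h^2$. In particular, $\phi_h$ resolves $\Gamma(t)$, and $F_h(Y_{h,i})$ is well defined.*

*Proof.* By the definition of $|\!|\!|\cdot|\!|\!|$ and (5.10),
$$
\|\mathbf e\|_{\infty,\mathcal D}\lesssim h^{-3/2}E\le Mh^{k-3/2},\qquad\|\psi_r\|_{\infty,\mathcal O}\lesssim D\le Mh^{k-1/2}.
$$
Let $\Gamma'$ be a level surface of $\phi(t_n)$ in $U$. By (3.7), $h^l\|\psi_s\|_{H^l(\Gamma')}\lesssim\mu_l$. The Gagliardo–Nirenberg inequality on the two-dimensional surface $\Gamma'$ gives
$$
\|\psi_s\|_{\infty,\Gamma'}\lesssim\|\psi_s\|_{\Gamma'}^{\frac k{k+1}}\|\psi_s\|_{H^{k+1}(\Gamma')}^{\frac1{k+1}}\lesssim h^{-1}E^{\frac k{k+1}}(hD)^{\frac1{k+1}}\le Mh^{k-1+\frac1{2k+2}} .
$$
Since $k\ge3$, each of these bounds has a positive power of $h$ to spare. The claims follow for $h\le h_0(M)$, using (3.5) for the last one. ∎

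The next lemma identifies the response of the discrete pressure to the error in the surface.

**Lemma 5.4.** *Let $\pi=\mathcal H_t(a\psi_s)$ and $\bar p=p^*-\pi$. The solution of (4.1a) satisfies $\|p_h-\bar p\|_{H^1(\mathcal D)}\lesssim D$.*

*Proof.* By (3.7) and (3.8),
$$
h^l\|\pi\|_{H^l(Q)}\lesssim\mu_l.\tag{5.12}
$$
In particular $h^k\|\bar p\|_{H^{k+1}(Q)}\lesssim D$. From (5.1) and (5.3) we get, for $q\in V_h(\mathcal D)$,
$$
\|\bar p-I_h\bar p\|_{H^1(\mathcal D)}\lesssim D,\qquad|A(\bar p-I_h\bar p,q)|\lesssim D\|q\|_A .
$$
By (5.7c), it remains to show $|A(p_h-\bar p,q)|\lesssim D\|q\|_A$. The function $\bar p$ is smooth and $\partial_3\bar p=-g$ on $\Sigma$. Integration by parts gives $A(p_h-\bar p,q)=T_1+T_2+T_3+T_4$, where
$$
\begin{aligned}
T_1&=2(\operatorname{tr}(\nabla\mathbf w^*\nabla\mathbf e),q)_{\Omega_h},&T_2&=(\operatorname{tr}(\nabla\mathbf e\nabla\mathbf e),q)_{\Omega_h},\\
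T_3&=(\operatorname{tr}(\nabla\mathbf w^*\nabla\mathbf w^*)+\Delta p^*-\Delta\pi,q)_{\Omega_h},\qquad&T_4&=-(\bar p,\lambda h^{-1}q-\mathbf n_h\cdot\nabla q)_{\Gamma_h}.
\end{aligned}
$$

In $T_1$ we move the derivative off $\mathbf e$. The boundary term on $\Sigma$ contains the factor $\mathbf e\cdot\nabla w_3^*$, which vanishes because $e_3=w_3^*=0$ there. With (5.3),
$$
|T_1|\lesssim\|\mathbf e\|_{\mathcal D}\|q\|_{H^1(\mathcal D)}+\|\mathbf e\|_{\Gamma_h}\|q\|_{\Gamma_h}\lesssim E\|q\|_A .
$$

We have $\|\nabla\mathbf e\|_{\mathcal D}\lesssim h^{-1}E$ and $\|\nabla\mathbf e\|_{\infty,\mathcal D}\lesssim h^{-5/2}E$, so $\|\nabla\mathbf e\|_{L^3(\mathcal D)}\lesssim h^{-3/2}E$. The smooth domain $\{\phi(t)<h\}$ lies between $\Omega_h$ and $\mathcal D$, and the Sobolev inequality on it gives $\|q\|_{L^6(\Omega_h)}\lesssim\|q\|_A$. Since $h^{-5/2}E\le Mh^{1/2}\le1$,
$$
|T_2|\lesssim h^{-5/2}E^2\|q\|_A\le E\|q\|_A .
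$$

In $T_3$, the function $\operatorname{tr}(\nabla\mathbf w^*\nabla\mathbf w^*)+\Delta p^*$ is $O(h^k)$ by (2.3) and (3.2). The smooth function $\Delta\pi$ vanishes in $\Omega(t)$, and $\Omega_h\setminus\Omega(t)$ has thickness $O(h^2)$. Integrating twice along normals, we get $\|\Delta\pi\|_{\Omega_h}\lesssim h^4\|\pi\|_{H^4(Q)}\lesssim E$. Hence $|T_3|\lesssim E\|q\|_A$.

Finally, $|T_4|\lesssim h^{-1/2}\|\bar p\|_{\Gamma_h}\|q\|_A$. On $\Gamma_h$ we have $\phi^*=-\psi$, and therefore $p^*=a^*\psi$. Thus
$$
\bar p=a^*\psi_r+(a^*-a)\psi_s+(a\psi_s-\pi)\qquad\text{on }\Gamma_h .
$$
By (5.3) and (3.5), the first two terms have $L^2(\Gamma_h)$ norm $\lesssim hD$. The third term vanishes on $\Gamma(t)$. By (5.4), (5.1) and (5.12), its norm is $\lesssim h^{1/2}N_{\mathcal O}(a\psi_s-\pi)\lesssim h^{1/2}E$. Hence $|T_4|\lesssim D\|q\|_A$. ∎

**Lemma 5.5.** *The discrete vector field satisfies*
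$$
|\!|\!|F_h(Y_{h,i})-F(t,Y_i^*)-L(t)z_i|\!|\!|\lesssim D .
$$

*Proof.* Put $(\mathbf W,B)=F(t,Y_i^*)+L(t)z_i$. By Lemma 3.1 and (5.9), $h^{k+1}\|(\mathbf W,B)\|_{k+1}\lesssim D$. In view of (5.1), it suffices to prove
$$
\|\mathbf W_h-I_h\mathbf W\|_{\mathcal D}+h^{-1/2}\|B_h-I_hB\|_{\mathcal O}\lesssim D .
$$

*Velocity.* Since $W_3=0$ on $\Sigma$, we have $I_h\mathbf W\in\mathbf V_h(\mathcal D)$. Equation (4.1b) is an orthogonal projection, so we only need to bound the $L^2(\mathcal D)$ norm of
$$
\begin{aligned}
\mathbf W-(\mathbf g-\mathbf w_h\cdot\nabla\mathbf w_h-\nabla p_h)={}&\nabla(p_h-\bar p)+(\mathbf w^*-\mathbf w)\cdot\nabla\mathbf e_s+\mathbf w^*\cdot\nabla\mathbf e_r\\
&+\mathbf e\cdot\nabla\mathbf w^*+\mathbf e\cdot\nabla\mathbf e+\mathbf R_1 .
\end{aligned}
$$
Here $\mathbf R_1$ is the first component of $R(t)$. Up to constants, the six terms are bounded by $D$, $hE$, $D$, $E$, $E$ and $h^k$. This follows from Lemma 5.4, (3.5), (5.11), Lemma 5.3 and (3.2).

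*Level set function.* We subtract $I_hB$ in (4.1c), test with $B_h-I_hB$, and use (5.7b), (5.1) and (5.3):
$$
h^{-1/2}\|B_h-I_hB\|_{\mathcal O}\lesssim\|B+\mathbf w_h\cdot\nabla\phi_h\|_{\Gamma_h}+h^{1/2}\|\mathbf n_h\cdot\nabla B\|_{\omega_h}+D.\tag{5.13}
$$
On $\mathcal O$ we have $B=B^*+B_s$, where $B_s=-(\mathbf e_s\cdot\mathbf n+\mathbf w\cdot\nabla\psi_s)\circ\mathbf P_t$. Since $\nabla\phi^*\cdot\nabla B^*=0$ and $\mathbf n\cdot\nabla B_s=0$, estimate (5.2) gives
$$
|\mathbf n_h\cdot\nabla B|\lesssim|\nabla\psi|+h|\nabla B_s| .
$$
By (5.9), the second term on the right of (5.13) is therefore $\lesssim E$.

For the first term we write
$$
\begin{aligned}
B+\mathbf w_h\cdot\nabla\phi_h={}&(B^*+\mathbf w^*\cdot\nabla\phi^*)+(B_s+\mathbf e_s\cdot\mathbf n+\mathbf w\cdot\nabla\psi_s)\\
&+\mathbf e_r\cdot\nabla\phi_h+\mathbf e_s\cdot(\nabla\phi_h-\mathbf n)+\mathbf w^*\cdot\nabla\psi_r+(\mathbf w^*-\mathbf w)\cdot\nabla\psi_s .
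\end{aligned}
$$
The first bracket vanishes where $\phi^*=0$. On $\Gamma_h$ it is therefore bounded by $C|\phi^*|=C|\psi|$, and its norm is $\lesssim E$. The second bracket vanishes on $\Gamma(t)$, and its $N_{\mathcal O}$ norm is $\lesssim h^{-1/2}E$ by (5.9). By (5.4), its norm on $\Gamma_h$ is $\lesssim E$. By (5.2), (5.3) and (3.5), the last four terms are bounded in $L^2(\Gamma_h)$ by constants times $h^{1/2}D$, $h^{1/2}E$, $D$ and $hE$. ∎

We can now prove (5.11). Subtracting (3.3) and (3.12) from (4.2) gives
$$
r_i=\big(Y_h^n-Y(t_n)-z_0\big)+\Delta t\sum_{j<i}\alpha_{ij}\Big(F_h(Y_{h,j})-F(t_n+c_j\Delta t,Y_j^*)-L(t_n+c_j\Delta t)z_j\Big).
$$
The first term has norm $\lesssim hD$ by Lemma 5.2, (5.1) and $h^k\le D$. By Lemma 5.5 and induction over $i$, hypothesis (5.10) thus implies (5.11) for all $i\le S+1$.

In particular, $\widetilde\phi_h$ resolves $\Gamma(t_{n+1})$ by Lemma 5.3, so the correction is well defined. Put $\widetilde y=(\widetilde{\mathbf e},\widetilde\psi)=Y_{h,S+1}-I_hY(t_{n+1})$. From (5.11), (3.5) and (5.1) we obtain
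$$
|\!|\!|\widetilde y-z_{S+1}|\!|\!|\lesssim hD_n,\qquad|\!|\!|\widetilde y|\!|\!|+|\!|\!|Y_{h,S+1}-Y(t_{n+1})|\!|\!|\lesssim E_n.\tag{5.14}
$$

### 5.4. Stability analysis

The correction dissipates the weighted energy, although it does not contain the weight.

**Lemma 5.6.** *Under (5.10) there is $c>0$, independent of $h$, $n$ and $M$, such that*
$$
\mathcal E_{t_{n+1}}(y^{n+1})+c\,\Delta t\,D_{n+1}^2\le\mathcal E_{t_{n+1}}(\widetilde y)+C\Delta t\,E_n^2 .
$$

*Proof.* All quantities are taken at $t_{n+1}$, and we write $y^{n+1}=(\mathbf e,\psi)$. Since $\widetilde\phi_h=0$ on $\Gamma_h$, equations (4.3) read
$$
(\mathbf e-\widetilde{\mathbf e},\mathbf v)_{\Omega_h}+\Delta t\,s_\Omega(\mathbf e,\mathbf v)=-\Delta t\,s_\Omega(I_h\mathbf w,\mathbf v),\tag{5.15a}
$$
$$
(\psi-\widetilde\psi,\chi)_{\Gamma_h}+\Delta t\,s_\Gamma(\psi,\chi)=\Delta t\,\ell(\chi),\tag{5.15b}
$$
where
$$
\ell(\chi)=h^{-1}(1-\mathbf n_h\cdot\nabla I_h\phi,\mathbf n_h\cdot\nabla\chi)_{\omega_h}-h^{-3}j_{\mathcal O}(I_h\phi,\chi).
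$$
By (5.1) and (3.2), $s_\Omega(I_h\mathbf w,I_h\mathbf w)\lesssim h^{2k}$. By (5.2),
$$
1-\mathbf n_h\cdot\mathbf n=\tfrac12|\mathbf n_h-\mathbf n|^2\lesssim h\,|\nabla(\widetilde\phi_h-\phi)| .
$$
The band has volume $O(h)$, so (5.1) and (5.14) give $|\ell(\chi)|\lesssim E_n\,s_\Gamma(\chi,\chi)^{1/2}$.

We first test with $\mathbf v=\mathbf e$ and $\chi=\psi$. This gives
$$
\|\mathbf e\|_{\Omega_h}^2+\Delta t\,s_\Omega(\mathbf e,\mathbf e)\le\|\widetilde{\mathbf e}\|_{\Omega_h}^2+C\Delta t\,h^{2k}\tag{5.16}
$$
and $\|\psi\|_{\Gamma_h}^2+\Delta t\,s_\Gamma(\psi,\psi)\lesssim E_n^2$. By Lemma 5.1, $E_{n+1}\lesssim E_n$.

To obtain the weighted estimate, we test (5.15b) with $\chi=I_h(a\psi)$. On an element, or on the two elements at a face, let $\bar a\ge a_0$ be one value of $a$. There we have
$$
\chi=\bar a\psi+I_h\big((a-\bar a)\psi\big),
$$
and the local $L^2$ norm of the last term is at most $Ch$ times that of $\psi$. We apply inverse inequalities to each local term of $s_\Gamma$ and use $h^{-1/2}\|\psi\|_{\mathcal O}\lesssim E_n$. With $|\psi|_s=s_\Gamma(\psi,\psi)^{1/2}$, this yields
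$$
s_\Gamma(\psi,\chi)\ge a_0|\psi|_s^2-CE_n|\psi|_s,\qquad|\chi|_s\lesssim|\psi|_s+E_n,\qquad\|\chi-a\psi\|_{\Gamma_h}\lesssim hE_n .
$$
Moreover, $\|\psi-\widetilde\psi\|_{\Gamma_h}\lesssim E_n$. Young's inequality and (3.1) now give
$$
(a\psi,\psi)_{\Gamma_h}+a_0\Delta t\,|\psi|_s^2\le(a\widetilde\psi,\widetilde\psi)_{\Gamma_h}+C\Delta t\,E_n^2 .
$$
We add (5.16) and the inequality $\Delta t\,E_{n+1}^2\lesssim\Delta t\,E_n^2$. By (5.5), passing to the exact geometry on both sides costs at most $ChE_n^2$. ∎

**Theorem 5.7.** *Assume that $\Gamma_h^n$ is the zero level of a function that resolves $\Gamma(t_n)$, and that (5.10) holds. For $h\le h_0(M)$, the next step is well defined, $\widetilde\phi_h$ resolves $\Gamma(t_{n+1})$, and*
$$
\mathcal E_{t_{n+1}}(y^{n+1})+c\,\Delta t\,D_{n+1}^2\le\mathcal E_{t_n}(y^n)+C\Delta t\,E_nD_n,\tag{5.17}
$$
*with $c$ and $C$ independent of $M$.*

*Proof.* The first two claims were proved in section 5.3. By (5.3), the quadratic form $\mathcal E_t$ is bounded by $C|\!|\!|\cdot|\!|\!|^2$. Hence Lemma 5.2 and (5.14) give
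$$
|\mathcal E_{t_n}(z_0)-\mathcal E_{t_n}(y^n)|+|\mathcal E_{t_{n+1}}(\widetilde y)-\mathcal E_{t_{n+1}}(z_{S+1})|\lesssim hE_nD_n .
$$
We combine this with Lemmas 3.3 and 5.6, and use (3.1) and $E_n\le D_n$. ∎

### 5.5. Error estimate

We can now state and prove the main result.

**Theorem 5.8.** *Let (2.1) have a smooth solution on $[0,T]$ that satisfies (2.2). Let $k\ge3$, and use an explicit Runge–Kutta scheme of order at least $k$ with nodes in $[0,1]$. Assume (3.1) with arbitrary $0<\gamma_1\le\gamma_2$. Let $c_\delta\ge3+\gamma_2\max|V|$, and let $\lambda$ be sufficiently large.*

*Then there are $h_0>0$ and $C$ such that, for $h\le h_0$, the method (4.1)–(4.3) is well defined up to time $T$. Each $\Gamma_h^n$ is a Lipschitz normal graph over $\Gamma(t_n)$ of height at most $Ch^{k-1}$, and*
$$
\max_{0\le n\le N}\Big(\|\mathbf w_h^n-\mathbf w(t_n)\|_{\Omega(t_n)}+\|\operatorname{dist}(\cdot,\Gamma(t_n))\|_{\Gamma_h^n}\Big)\le Ch^k,\tag{5.18}
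$$
$$
\Delta t\sum_{n=0}^{N-1}\Big(\|p_h^n-p(t_n)\|_{\Omega(t_n)}^2+\|\operatorname{div}\mathbf w_h^n\|_{\Omega(t_n)}^2\Big)\le Ch^{2k}.\tag{5.19}
$$
*The constants do not depend on how the surfaces cut the mesh.*

*Proof.* The assumptions of Theorem 5.7 hold for $n=0$ if $M\ge2$. Suppose that they hold for the indices $0,\dots,n$. We sum (5.17) over these indices and apply Young's inequality:
$$
\mathcal E_{t_{n+1}}(y^{n+1})+\frac c2\,\Delta t\sum_{m=0}^{n+1}D_m^2\lesssim h^{2k}+\Delta t\sum_{m=0}^nE_m^2 .
$$
By Lemma 5.1 and the bound $a\ge a_0$, which is the Taylor sign condition,
$$
E_{n+1}^2\lesssim h^{2k}+\mathcal E_{t_{n+1}}(y^{n+1})+h^2D_{n+1}^2 .
$$
Since $h^2\lesssim\Delta t$, we conclude that
$$
E_{n+1}^2+\Delta t\sum_{m=0}^{n+1}D_m^2\lesssim h^{2k}+\Delta t\sum_{m=0}^nE_m^2 .
$$
The same inequality holds for all smaller indices. The discrete Gronwall inequality gives
$$
E_{n+1}^2+\Delta t\sum_{m=0}^{n+1}D_m^2\le C_0^2h^{2k},\tag{5.20}
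$$
where $C_0$ is independent of $M$. We choose $M=\max\{2,\,C_0(1+\gamma_1^{-1/2})\}$ and then $h_0=h_0(M)$. With this choice (5.10) holds for $n+1$, and the induction closes.

The velocity and divergence bounds follow from (5.20) and (5.1). On $\Gamma_h^{n+1}$, the distance to $\Gamma(t_{n+1})$ equals $|\widetilde\phi_h-\phi(t_{n+1})|$. By (5.14) and (5.3), its $L^2$ norm is $\lesssim E_n$ and its maximum is $\lesssim h^{-1}E_n$. For $\Gamma_h^0$ these bounds follow from interpolation.

In the first stage we have $p_1^*=p(t_n)$ in $\Omega(t_n)$. Lemma 5.4 and (5.12) therefore give $\|p_h^n-p(t_n)\|_{\Omega(t_n)}\lesssim D_n$. Together with (5.20), this proves (5.19). ∎

**Remark 5.9.** An inverse inequality and (5.20) also give $\|\nabla(\mathbf w_h^n-\mathbf w(t_n))\|_{\infty,\Omega(t_n)}\lesssim h^{k-5/2}$. In particular, the vorticity converges uniformly up to the free surface.

## 6. Algebraic stability

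All matrices in the method are symmetric. Their conditioning does not depend on the position of the computed surface.

**Corollary 6.1.** *Under the assumptions of Theorem 5.8, all matrices are positive definite. In the nodal basis, their spectral condition numbers are $O(h^{-2})$ for (4.1a), $O(1)$ for (4.1b) and (4.1c), and $O(h^{-1})$ for (4.3a) and (4.3b).*

*Proof.* For $v\in V_h(G)$, the quantity $\|v\|_G^2$ is equivalent to $h^3$ times the squared Euclidean norm of the nodal vector. This settles (4.1b). Every geometry used by the method resolves the exact surface. Thus Lemma 5.1, (5.3) and inverse inequalities give
$$
\begin{aligned}
\|q\|_{\mathcal D}^2&\lesssim A(q,q)\lesssim h^{-2}\|q\|_{\mathcal D}^2,\\
h^{-1}\|\chi\|_{\mathcal O}^2&\lesssim\|\chi\|_{\Gamma_h}^2+h^2s_\Gamma(\chi,\chi)\lesssim h^{-1}\|\chi\|_{\mathcal O}^2,\\
\|\mathbf v\|_{\mathcal D}^2&\lesssim\|\mathbf v\|_{\Omega_h}^2+\Delta t\,s_\Omega(\mathbf v,\mathbf v)\lesssim h^{-1}\|\mathbf v\|_{\mathcal D}^2,\\
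h^{-1}\|\chi\|_{\mathcal O}^2&\lesssim\|\chi\|_{\Gamma_h}^2+\Delta t\,s_\Gamma(\chi,\chi)\lesssim h^{-2}\|\chi\|_{\mathcal O}^2 .
\end{aligned}
$$
The claims follow. ∎

## 7. Conclusions and open problems

We have shown that the extension-based Eulerian approach of [18] leads to a convergent method of arbitrarily high order for three-dimensional inviscid free surface flow with vorticity. The discrete operators do not have to reproduce the cancellation between pressure and surface motion exactly. They only have to be consistent on smooth perturbations, because the stabilization controls the rest of the error. Several questions remain open.

The order $k$ equals the spatial order proved in [18]. It is half an order below the usual $L^2$ bound for stabilized methods for transport on fixed domains, and we do not claim that it is optimal. The loss comes from the strong penalty, which the proof needs. It would be interesting to know whether a weaker penalty is stable, and whether the degrees $k=1,2$ can be included.

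The result is asymptotic. The ratio $\Delta t/h$ is arbitrary, but $C$ and $h_0$ depend on it. We have not studied quadrature errors, and we report no computations. A good choice of the parameters in practice requires experiments.

The theorem holds only while the solution is smooth and the surface stays embedded and away from the bottom. It covers overturning waves before they touch down, but not splashes or contact lines.

Finally, surface tension raises the order of the linearized operator to $3/2$. This changes the energy, the natural time step and the weight of the penalty. We expect the mechanism of Lemmas 3.3 and 5.2 to apply in that case and to other hyperbolic systems on evolving surfaces, but this is not proved here.
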